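\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\Gather}{\textsc{Gather}}
\newcommand{\Matched}{\textsc{Matched}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}

\newtheorem{openproblem}{Open Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}{Algorithm}

\title{Beating Two-Thirds for Dynamic Matching Size\\ in Polylogarithmic Time}
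\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of estimating the maximum matching size of an $n$-vertex graph under edge insertions and deletions. Behnezhad [SODA'23] obtained a $.501$-approximation in $\poly\log n$ update time and, for bipartite graphs, a $(2/3+10^{-6})$-approximation in $O(\sqrt n)$ update time. The first ratio has since been raised to $2-\sqrt2\approx .585$, while all known algorithms that reach $2/3$ take polynomial time per update.

We improve both results with one algorithm. For any fixed $\epsilon>0$, it maintains a $(.67-\epsilon)$-approximation of the maximum matching size of a general graph in $\poly\log n$ worst-case update time, against adaptive adversaries.

Earlier algorithms augment a maintained matching using one greedy matching, which they access in sublinear time. We show how to use any constant number of adaptively chosen greedy matchings in $\Ot(n)$ total time. The rounds communicate only through vertex prices, and these prices can be learned from a small sample: where the graph has degree $d$, it suffices to inspect $O(n/d)$ vertices, each in $\Ot(d)$ time.
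\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a graph on $n$ fixed vertices that starts empty and undergoes edge insertions and deletions. We want to report, after every update, an approximation of its maximum matching size $\mu(G)$. The central question is how good this approximation can be if each update must be processed in $\poly\log n$ time.

\paragraph{Polylogarithmic Update Time:} A maximal matching gives the ratio $1/2$ within this budget \cite{BGS11}. For the matching size, this ratio was first exceeded by Behnezhad \cite{Beh23} and by Bhattacharya, Kiss, Saranurak, and Wajc \cite{BKSW23}. They obtained $.501$ and $.506$ respectively for general graphs, and almost $2-\sqrt2\approx.585$ for bipartite graphs. Azarmehr, Behnezhad, and Roghani \cite{ABR24} extended the latter ratio to general graphs, and theirs is the best published bound that we know of. All three algorithms imitate two-pass streaming algorithms, for which $2-\sqrt2$ is a known obstacle \cite{Kon18,KN21}. The following question is raised in \cite{ABR24}.

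\begin{openproblem}\label{open:sqrt}
Can a $(2-\sqrt2+\Omega(1))$-approximation of $\mu(G)$ be maintained in $\poly\log n$ update time?
\end{openproblem}

\paragraph{$2/3$-Approximation:} Larger ratios are known with polynomial update time. Bernstein and Stein \cite{BS15,BS16} maintain an almost $2/3$-approximate matching in $O(\sqrt n)$ update time. The second main theorem of \cite{Beh23} gives the ratio $2/3+10^{-6}$ in the same time, for the matching size of bipartite graphs. Bhattacharya, Kiss, and Saranurak \cite{BKS23} maintain a $(1-\epsilon)$-approximation of the size in $n^{1-\Omega_\epsilon(1)}$ time. To our knowledge, the ratio $2/3$ has not been reached unconditionally in $n^{o(1)}$ update time, even for bipartite graphs.

Our main result answers Open Problem~\ref{open:sqrt}, and its ratio exceeds $2/3$.

\begin{theorem}\label{thm:main}
For any fixed $\epsilon>0$, there is a randomized fully dynamic algorithm that w.h.p.\ maintains a $(.67-\epsilon)$-approximation of the maximum matching size of a general graph, in $\poly\log n$ worst-case update time. It works against adaptive adversaries.
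\end{theorem}

Theorem~\ref{thm:main} strengthens both main theorems of \cite{Beh23}. It raises the ratio of the first from $.501$ to almost $.67$. It reduces the update time of the second from $O(\sqrt n)$ to $\poly\log n$, improves its ratio, and removes the assumption of bipartiteness. As a warm-up, Section~\ref{sec:warm} obtains the ratio $2/3-\epsilon$ by a shorter argument.

\subsection{Perspective: What Remains Open}

The strongest result one could hope for is a $(1-\epsilon)$-approximation in $\poly\log n$ update time. We do not prove this, and we do not claim that $.67$ is optimal. For maintaining the edges of a $(1-\epsilon)$-approximate matching, the update time has been bounded in terms of the density of ordered Ruzsa--Szemer\'edi graphs \cite{BG24,AKK25}, which is not known. Theorem~\ref{thm:main} needs no such hypothesis. Like the algorithms of \cite{Beh23,BKSW23,ABR24}, however, it maintains only the size.

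\section{Technical Overview}\label{sec:overview}

This section is informal. By a reduction of \cite{Beh23}, we may spend $\poly\log n$ time per update on a data structure, and must then answer a query in $\Ot(n)$ time with additive error $\epsilon n$.

\paragraph{The Cost of Adaptivity:} In a graph of degree $d$, one can decide whether a random vertex is matched by a random greedy matching in $\Ot(d)$ time \cite{Beh21}. So a query can estimate the size of one greedy matching, on any subgraph induced by explicitly known vertices. If a second greedy matching is defined in terms of the first, the costs multiply. This is why earlier algorithms stop after one.

\paragraph{Learning from a Sample:} Suppose that the maintained structure consists of disjoint copies of $K_{d,d}$, which we call blocks, and that all degrees are $O(d)$. We compute a greedy matching from the blocks to the remaining vertices. A block gains only if both of its sides find partners outside. If only its left side does, the next greedy matching should favor its right side. The block can learn this by inspecting a few of its vertices. There are $O(n/d)$ blocks and an inspection takes $\Ot(d)$ time, so \emph{all} blocks can adjust in $\Ot(n)$ time. The next greedy matching depends only on these explicit adjustments. Hence the costs of the rounds add.

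In general, we maintain a fractional matching $x$ with $O(\log n)$ levels, in the style of \cite{BHI18,BHN17}. Edges of level $i$ have weight $2^{-i}$, and a vertex of level $i$ has $O(2^i)$ neighbors that are not saturated by $x$. We sample at rate about $2^{-i}$ on level $i$. The adjustments take the form of explicit prices $z_v$ that nearly form a fractional vertex cover of the support of $x$. They are derived from an implicit run of online gradient descent \cite{Zin03} on the dual of the matching LP.

Primal--dual boosting of greedy matchings is familiar from streaming algorithms \cite{AG13}. Using sampled vertices to learn who has many neighbors in an implicit set goes back to \cite{BRR23,BKS23}, where it costs polynomial factors. What is new here is that the maintained levels make the sampling rate cancel the cost of a sample.

\paragraph{Reaching and Beating 2/3:} The framework leaves a static problem. Given prices, choose one greedy matching that is profitable when the use of a saturated vertex $v$ costs $z_v$. Letting every saturated vertex of price at most $2/3$ compete for the free vertices gives the ratio $2/3$. To do better, we let free vertices offer their capacity at a range of prices, as in online matching \cite{KP00}. We also occasionally match cheap saturated vertices to each other, and we randomize the matching on the lowest level.

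\section{Preliminaries}

We write $V$ for the vertex set, $H[R]$ for the subgraph of $H$ induced by $R$, $V(M)$ for the vertices covered by a matching $M$, and $s^+=\max\{s,0\}$. A number $\widetilde\mu$ is an $\alpha$-approximation if $\alpha\mu(G)\le\widetilde\mu\le\mu(G)$. For edge weights $y$, we let $|y|$ be their sum and $y(v)$ their sum at the vertex $v$. The matching polytope $\mathcal P(H)$ is the convex hull of the matchings of $H$. The abbreviation w.h.p.\ means with probability $1-n^{-c}$ for an arbitrarily large constant $c$.

Throughout, $\epsilon\le1/8$ is a fixed power of $1/2$. The notation $O(\epsilon n)$ hides only absolute constants. Bounds on running times and degrees may hide factors that depend on $\epsilon$, and $\Ot(\cdot)$ also hides $\poly\log n$ factors. We assume that $n$ exceeds a constant depending on $\epsilon$, since smaller graphs can be handled exactly.

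We use the following case of a reduction in \cite{Beh23}, which builds on the vertex sparsification of \cite{Kis22}.

\begin{proposition}[{\cite[Lemma 4.1]{Beh23}}]\label{prop:reduction}
Suppose that for every fixed $\epsilon>0$ there is a data structure with $\poly\log n$ worst-case update time that, when queried, returns in $\Ot(n)$ time a number $\widetilde\mu\in[-n,n]$ with $\alpha\mu(G)-\epsilon n\le\E[\widetilde\mu]\le\mu(G)$. Then for every fixed $\epsilon>0$, an $(\alpha-\epsilon)$-approximation of $\mu(G)$ can be maintained w.h.p.\ in $\poly\log n$ worst-case update time. If the data structure works against adaptive adversaries, so does the resulting algorithm.
\end{proposition}

As in \cite{Beh23}, we call such a data structure a \emph{semi-dynamic} algorithm.

\begin{proposition}[\cite{DP14}]\label{prop:DP}
A $(1-\epsilon)$-approximate maximum weight matching of a general graph with $m$ edges can be found in $O(m\epsilon^{-1}\log\epsilon^{-1})$ time.
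\end{proposition}

The next fact is a standard use of the blossom inequalities.

\begin{fact}\label{fact:blossom}
Let $y\in\mathcal P(G)$, and let $x'$ give each edge of $G$ a weight in $[0,2\epsilon^2]$. If $y(v)+x'(v)\le1$ for all $v$, then $|y|+|x'|\le(1+2\epsilon)\mu(G)$.
\end{fact}
\begin{proof}
Consider the weight of $y+x'$ inside a vertex set of odd size $s$. If $s\le1/\epsilon$, it is at most $\frac{s-1}2+\epsilon^2s(s-1)\le(1+2\epsilon)\frac{s-1}2$. Otherwise $s-1\ge1/\epsilon$, and it is at most $\frac s2\le(1+\epsilon)\frac{s-1}2$. By Edmonds' theorem \cite{Edm65}, $(y+x')/(1+2\epsilon)\in\mathcal P(G)$.
\end{proof}

\section{Warm-Up: Two-Thirds for General Graphs}\label{sec:warm}

The goal of this section is the following weaker form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:warm}
Theorem~\ref{thm:main} holds with $2/3$ in place of $.67$.
\end{theorem}

We first state a general lemma, used for both theorems, that reduces the dynamic problem to the design of a single round.

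\subsection{Plans and Rules}

The input of a round is a graph $H$ on $V$, a set $A\subseteq V$ of \emph{active} vertices, and prices $z\in[0,1]^V$. We write $R:=V\setminus A$. In the application, the active vertices are roughly those saturated by the maintained fractional matching.

\begin{definition}[Plan]\label{def:plan}
A \emph{plan} consists of the following.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item A matching $M_0$ of $H[R]$. The vertices of $R\setminus V(M_0)$ are \emph{free}.
\item A set $U\subseteq A$ of \emph{held} vertices. The vertices of $A\setminus U$ are \emph{released}.
\item An integer $K\ge1$, bounded in terms of $\epsilon$, and a symmetric \emph{compatibility} relation on $V\times[K]$ that can be tested in $O(1)$ time. The pairs $(v,k)$ are the \emph{nodes} of $v$.
\end{itemize}
We require that (i) nodes of vertices in $V(M_0)$ are compatible with no node; (ii) nodes of held vertices are compatible only with nodes of free vertices; and (iii) if $K>1$, every compatible pair contains a node of a held vertex. The plan defines a graph $\Gamma$ in which $(u,k)$ and $(v,k')$ are adjacent if they are compatible and $uv\in H$.
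\end{definition}

Let $Y$ be a maximal matching of $\Gamma$. Define $y$ by putting weight $1$ on each edge of $M_0$, and adding weight $1/K$ to $uv$ for each edge of $Y$ between a node of $u$ and a node of $v$. If $K=1$, then $y$ is a matching. Otherwise it is the vertex-disjoint union of $M_0$ and a bipartite fractional matching. In both cases $y\in\mathcal P(H)$. The \emph{residual capacities} and the \emph{value} of the round are
\[
r_v:=\begin{cases}1-y(v)&v\in U,\\0&v\notin U,\end{cases}
\qquad\qquad
\val:=|y|+\sum_v z_vr_v .
\]
For $e\in Y$, let $W_e:=1-z_u$ if $e$ contains a node of a held vertex $u$, and let $W_e:=1$ otherwise. Then
\begin{equation}\label{eq:val}
\val=|M_0|+\sum_{v\in U}z_v+\frac1K\sum_{e\in Y}W_e .
\end{equation}

Call a function $B:[0,1]\to[0,1]$ \emph{balanced} if $s-B(s)$ is nondecreasing and $B(s)+B(1-s)\le1$ for all $s$. If $s+s'\ge1$, then $s'-B(s')\ge(1-s)-B(1-s)\ge B(s)-s$. That is,
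\begin{equation}\label{eq:balanced}
(s-B(s))+(s'-B(s'))\ge0\qquad\text{whenever }s+s'\ge1 .
\end{equation}

\begin{definition}[Rule]\label{def:rule}
An \emph{$\alpha$-rule} consists of a balanced function $B$ and a randomized procedure. The procedure is given $\epsilon$, $A$, $z$, and the graph $H[R]$, which has $O(n)$ edges. In $\Ot(n)$ time it outputs a plan such that, however the maximal matching $Y$ is then chosen,
\[
\E[\val]\ \ge\ \alpha\,\mu(H)+\sum_{v\in A}\big(z_v-B(z_v)\big)-O(\epsilon n).
\]
\end{definition}

\begin{lemma}[From Rules to Dynamic Algorithms]\label{lem:framework}
If an $\alpha$-rule exists, then Theorem~\ref{thm:main} holds with $\alpha$ in place of $.67$.
\end{lemma}

Lemma~\ref{lem:framework} is our main tool. Its proof is in Section~\ref{sec:framework}.

\subsection{A 2/3-Rule (Proof of Theorem~\ref{thm:warm})}

Let $B(s):=\min\{2/3,\max\{1/3,s\}\}$, which is balanced. Let $M_0$ be a $(1-\epsilon)$-approximate maximum matching of $H[R]$, found by Proposition~\ref{prop:DP} and extended to a maximal one. Take $U=A$ and $K=1$. Make the active vertices of price at most $2/3$ compatible with the free vertices.

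By \eqref{eq:val}, it suffices to show that
\[
|M_0|+\sum_{v\in A}B(z_v)+\sum_{e\in Y}W_e\ \ge\ \tfrac23\,\mu(H)-\epsilon n .
\]
Fix a maximum matching $M^\star$ of $H$, and let $N$ be the set of its edges inside $R$. We distribute the left side as follows. Each active vertex $v$ receives $B(z_v)$. An edge of $Y$ pays $1/3$ to its free endpoint and $2/3-z_u\ge0$ to its active endpoint $u$. Each vertex of $V(M_0)$ receives $1/3$. The remaining amount $|M_0|/3\ge|N|/3-\epsilon n$ pays $1/3$ to each edge of $N$, up to a total deficit of $\epsilon n$.

Every edge $uv\in M^\star$ now holds at least $2/3$, counting its endpoints.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item If $uv\in N$, it has $1/3$ of its own, and it has an endpoint in $V(M_0)$ by maximality.
\item If $u\in A$ and $v\in A\cup V(M_0)$, each endpoint has at least $1/3$.
\item Let $u\in A$ and let $v$ be free. If $z_u>2/3$, then $B(z_u)=2/3$. Otherwise $Y$ matches $u$ or $v$, so the edge holds at least $B(z_u)+\min\{1/3,\,2/3-z_u\}=2/3$.
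\end{itemize}
So this is a $2/3$-rule, and Lemma~\ref{lem:framework} gives Theorem~\ref{thm:warm}.\qed

\section{Beating Two-Thirds for General Graphs}\label{sec:beat}

Theorem~\ref{thm:main} follows at once from Lemma~\ref{lem:framework} and the next lemma.

\begin{lemma}\label{lem:rule}
There is a $.67$-rule.
\end{lemma}

The warm-up analysis can be tight for edges at a vertex of $V(M_0)$, for edges between an active and a free vertex, and for edges between two cheap active vertices. We treat these three cases in turn. All decimal constants below are exact.

\subsection{The Matching on the Inactive Vertices}

For $m\in[0,1]$, let
\[
D(m):=\max\{.3225\,m,\ .365\,m-.0175\}.
\]
We choose $M_0$ at random so that a vertex it covers with probability $m$ can be paid $D(m)$.

\begin{lemma}\label{lem:bottom}
In $\Ot(n)$ time we can sample a matching $M_0$ of $H[R]$ such that, with $m_v:=\Pr[v\in V(M_0)]$, every matching $N$ of $H[R]$ satisfies
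\[
\E|M_0|\ \ge\ .67\,|N|+\sum_{v\in R\setminus V(N)}D(m_v)-2\epsilon n .
\]
\end{lemma}
\begin{proof}
Let $d(m):=D(m)/m$, with $d(0):=.3225$, and let $\omega(m):=1/2-d(m)$. The function $\omega$ is $1$-Lipschitz and takes values in $(0,1)$.

We run the Frank--Wolfe method \cite{FW56} on distributions over maximal matchings of $H[R]$, starting from any one maximal matching. Given the current probabilities $m_v$, give each edge $uv$ the weight $\omega(m_u)+\omega(m_v)$. Compute a $(1-\epsilon)$-approximate maximum weight matching by Proposition~\ref{prop:DP}, and extend it to a maximal matching $M$. Stop if
\[
\sum_{v\in V(M)}\omega(m_v)\le\sum_{v\in R}m_v\,\omega(m_v)+\epsilon n .
\]
Otherwise, scale the distribution by $1-\epsilon$ and add $M$ with probability $\epsilon$. Such a step increases $\sum_v\int_0^{m_v}\omega\in[0,n]$ by at least $\epsilon^2n-\epsilon^2n/2$, so there are at most $2/\epsilon^2$ steps. We draw $M_0$ from the final distribution.

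By the stopping condition, $\sum_v m_v\omega(m_v)\ge\sum_{v\in V(N)}\omega(m_v)-2\epsilon n$. Put $\phi(m):=(1-m)d(m)$, so that $\omega(m)+D(m)=1/2-\phi(m)$. Then
\[
\E|M_0|=\sum_{v\in R}\big(m_v\omega(m_v)+D(m_v)\big)\ge\sum_{uv\in N}\big(1-\phi(m_u)-\phi(m_v)\big)+\sum_{v\in R\setminus V(N)}D(m_v)-2\epsilon n .
\]
It remains to show that $\phi(m_u)+\phi(m_v)\le.33$ for each edge $uv$ of $H[R]$. Write $f=1-m$. All matchings in the distribution are maximal, so $f_u+f_v\le1$. Each of the two terms equals either $.3225f$ or $\psi(f):=.365f-.0175\frac f{1-f}$, the latter only if $f<1$. The inequalities $(2f-1)^2\ge0$ and $(3f-1)^2\ge0$ give $\frac f{1-f}\ge4f-1$ and $\frac f{1-f}\ge\frac{9f-1}4$. Hence
\[
\psi(f)\le.295f+.0175\qquad\text{and}\qquad\psi(f)\le.325625f+.004375 .
\]
If both terms are of the form $\psi$, the first bound shows that their sum is at most $.295+.035=.33$. If at most one is, the second bound shows that it is at most $.325625+.004375=.33$.
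\end{proof}

\subsection{Two Plans}

We describe two plans that extend a given $M_0$. In each, we split the last sum in \eqref{eq:val} into nonnegative \emph{credits} of the vertices. The guarantees are expressed through the functions
\begin{align*}
g_1(W)&:=\max\Big\{\min\{.0185,\ (W-.15)^+\},\ \ \min\{.367,\ .632\,(W-.23)\}\Big\},\\
g_2(W)&:=\min\{1/3,\ (W-1/3)^+\}.
\end{align*}

\paragraph{The First Plan:} Take $U=A$ and $K=\epsilon^{-2}$. We run several \emph{markets} in parallel, where market $j$ has a price $\pi_j$ and a volume $\delta_j$. Market $0$ has $\pi_0=.15$ and $\delta_0=.0185$. Partition $[.2485,.597]$ into $J=\lceil.3485/\epsilon\rceil$ intervals $I_1,\dots,I_J$ of equal length. For $j\ge1$, let $\pi_j$ be the midpoint of $I_j$ and let $\delta_j\le\epsilon$ be its length.

Each free or active vertex takes a \emph{share} in each market, as follows.
\begin{itemize}[itemsep=0pt,topsep=3pt]
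\item A free vertex takes the share $\delta_j/\pi_j$ in every market $j$.
\item Let $u$ be active and $W:=1-z_u$. If $g_1(W)\le.0185$, then $u$ takes the share $1$ in market $0$ when $W>.15$, and no share otherwise.
\item If $g_1(W)>.0185$, let $\bar\pi:=.23+g_1(W)\le.597$. Then $u$ takes the share $\delta_j/(W-\pi_j)$ in market $0$ and in every market $j$ with $I_j\subseteq[.2485,\bar\pi]$.
\end{itemize}
A vertex with share $s$ in a market assigns $\lfloor sK\rfloor$ of its nodes to it, using different nodes for different markets. A node of an active vertex and a node of a free vertex are compatible if they are assigned to the same market. An edge of $Y$ in market $j$ with active endpoint $u$ credits $\pi_j/K$ to its free endpoint and $(1-z_u-\pi_j)/K$ to $u$.

\begin{claim}\label{cl:plan1}
The shares of each vertex sum to at most $1$. If $uv\in H$, where $u$ is active and $v$ is free, then the credits of $u$ and $v$ sum to at least $g_1(1-z_u)-2\epsilon$.
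\end{claim}
\begin{proof}
By convexity of $1/\pi$, the shares of a free vertex sum to at most
\[
\frac{.0185}{.15}+\int_{.2485}^{.597}\frac{d\pi}\pi<.12334+.87648<1 .
\]
For an active vertex, only the case $g_1(W)>.0185$ needs an argument. There $g_1(W)\le.632(W-.23)$, so $W-\bar\pi\ge.368(W-.23)>0$. The share in market $0$ is at most $\int_{.23}^{.2485}\frac{d\pi}{W-\pi}$. By convexity, the share in market $j\ge1$ is at most $\int_{I_j}\frac{d\pi}{W-\pi}$. So the total is at most $\ln\frac{W-.23}{W-\bar\pi}\le\ln\frac1{.368}<1$.

Now let $W=1-z_u$, and consider a market $j$ in which $u$ has a share $s>0$. Since $Y$ is maximal, it matches all nodes of $u$ in this market or all nodes of $v$ in this market. So the market credits at least $\min\{s(W-\pi_j),\delta_j\}-1/K$ to $u$ and $v$ together. The terms $1/K$ sum to at most $(J+1)/K\le\epsilon$.

If $g_1(W)\le.0185$, then $g_1(W)=\min\{.0185,(W-.15)^+\}$, and market $0$ supplies this amount. Otherwise each market of $u$ supplies its volume, for a total of at least $.0185+(\bar\pi-.2485)-\epsilon=g_1(W)-\epsilon$.
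\end{proof}

\paragraph{The Second Plan:} Call an active vertex \emph{cheap} if its price is below $z_0:=.1685$. Take $K=1$, release the cheap vertices, and hold the other active vertices. As in the warm-up, the active vertices of price at most $2/3$ are compatible with the free vertices. In addition, any two cheap vertices are compatible.

An edge of $Y$ between two cheap vertices credits $1/2$ to each. Any other edge $e\in Y$ credits $1/3$ to its free endpoint and $W_e-1/3$ to its active endpoint.

\begin{claim}\label{cl:plan2}
Let $uv\in H$. If $u$ is active and $v$ is free, their credits sum to at least $g_2(1-z_u)$. If both are cheap, their credits sum to at least $1/2$.
\end{claim}
\begin{proof}
If $z_u>2/3$, then $g_2(1-z_u)=0$. In the other cases $u$ and $v$ are compatible, so one of them is matched. A matched free vertex has credit $1/3$, a matched cheap vertex has credit at least $1/2$, and a matched held vertex $u$ has credit $2/3-z_u$.
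\end{proof}

\subsection{The Rule (Proof of Lemma~\ref{lem:rule})}

The rule draws $M_0$ by Lemma~\ref{lem:bottom}. Independently, it uses the first plan with probability $.95$ and the second with probability $.05$. Let $g:=.95\,g_1+.05\,g_2$, and define
\[
B(s):=\begin{cases}.33+g(s)&s<1/2,\\ .67-g(1-s)&s\ge1/2,\end{cases}
\qquad\qquad
b(s):=B(s)-.05\,s\cdot\one[s<z_0].
\]

\begin{claim}\label{cl:numbers}
The function $B$ is balanced. Moreover:
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=3pt]
\item If $s<z_0$, then $b(s)\ge.3225$ and $g(1-s)\ge.365$.
\item If $s\ge z_0$, then $b(s)\ge.3475$ and $b(s)+g(1-s)\ge.67$.
\item For all $s,m\in[0,1]$, we have $b(s)+(1-m)\,g(1-s)+D(m)\ge.67$.
\end{enumerate}
\end{claim}
\begin{proof}
The function $g$ is nonnegative, nondecreasing and $1$-Lipschitz, and $.17<g(1/2)<.171$. So $B$ takes values in $[0,1]$, has slope at most $1$ on both halves of $[0,1]$, and jumps downward at $1/2$. Also $B(1/2)<1/2$, and $B(s)+B(1-s)=1$ for $s\ne1/2$. Hence $B$ is balanced.

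(a) Here $b(s)=.33+.95(s-.15)^+-.05s$, which is smallest at $s=.15$, where it equals $.3225$. Since $.632(1-z_0-.23)>.367$, we have $g(1-s)=.95\cdot.367+.05/3>.365$.

(b) For $s\ge1/2$, we have $b(s)>.49$ and $b(s)+g(1-s)=.67$. For $z_0\le s<1/2$, we have $b(s)\ge.33+.95\cdot.0185>.3475$, and it remains to show that $g(s)+g(1-s)\ge.34$. Either one of $g_1(s)$ and $g_1(1-s)$ equals $.367$, or their sum is at least $.632(1-2\cdot.23)=.34128$. Also $g_2(s)+g_2(1-s)=1/3$. Thus $g(s)+g(1-s)\ge.95\cdot.34128+.05/3>.34$.

(c) If $s<z_0$, then by (a) the left side is at least $.3225+.365(1-m)+.365m-.0175=.67$. If $s\ge z_0$, then by (b) it is at least
\[
(1-m)\big(b(s)+g(1-s)\big)+m\big(b(s)+.3225\big)\ge.67 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rule}]
Both plans satisfy Definition~\ref{def:plan} and can be built in $\Ot(n)$ time. Let $\kappa_v$ be the expected credit of $v$. A cheap vertex is released with probability $.05$, so \eqref{eq:val} gives
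\[
\E[\val]-\sum_{v\in A}\big(z_v-B(z_v)\big)=\E|M_0|+\sum_{v\in A}b(z_v)+\sum_v\kappa_v .
\]
Fix a maximum matching $M^\star$ of $H$, and let $N$ be the set of its edges inside $R$. By Lemma~\ref{lem:bottom}, up to a total deficit of $2\epsilon n$, the term $\E|M_0|$ pays $.67$ to each edge of $N$ and $D(m_v)$ to each $v\in R\setminus V(N)$. Each vertex $v$ also receives $\kappa_v$, and it receives $b(z_v)$ if it is active. All these amounts are nonnegative. Consider an edge $uv\in M^\star\setminus N$ with $u\in A$.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item Suppose that $v\in R$. Then $v$ is free with probability $1-m_v$, independently of which plan is used. By Claims~\ref{cl:plan1} and~\ref{cl:plan2}, $\kappa_u+\kappa_v\ge(1-m_v)g(1-z_u)-2\epsilon$. By Claim~\ref{cl:numbers}(c), the two endpoints hold at least $.67-2\epsilon$.
\item If $u$ and $v$ are both cheap, they hold at least $2\cdot.3225+.05\cdot\frac12=.67$.
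\item If $v\in A$ and at most one endpoint is cheap, they hold at least $.3225+.3475=.67$.
\end{itemize}
Summing over $M^\star$ gives at least $.67\mu(H)-3\epsilon n$, as required.
\end{proof}

\section{The Semi-Dynamic Algorithm (Proof of Lemma~\ref{lem:framework})}\label{sec:framework}

Fix an $\alpha$-rule with balanced function $B$. We construct the semi-dynamic algorithm required by Proposition~\ref{prop:reduction}. Define $h$ by $2^h=\epsilon^{-6}$, and let $L:=\lceil\log_2n\rceil$. The \emph{levels} are the integers $h,\dots,L$.

\subsection{Data Structures}

We maintain a variant of the hierarchical fractional matchings of \cite{BHI18,BHN17}. Additive errors are harmless here, so it can be obtained by periodic rebuilding, as in \cite{BK22,Kis22}.

\begin{lemma}\label{lem:ds}
There is a deterministic data structure with $\poly\log n$ worst-case update time that maintains the following.
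\begin{itemize}[itemsep=0pt,topsep=3pt]
\item For each vertex $v$, a level $\ell(v)$ and a number $a_v\in[0,1]$.
\item For each level $i$, two sets $G_i,X_i$ of edges of $G$, each properly colored with $2^{i+3}$ colors. The edge of a given color at a given vertex, if any, can be found in $O(\log n)$ time.
\end{itemize}
The graph $G':=\bigcup_iG_i$ and the weights $x:=\sum_i2^{-i}\one_{X_i}$ satisfy:
\begin{enumerate}[label=(P\arabic*),itemsep=0pt,topsep=3pt,leftmargin=35pt]
\item $\mu(G')\ge\mu(G)-\epsilon n$.
\item If $uv\in G_i$, then $i\le\max\{\ell(u),\ell(v)\}$. If $uv\in X_i$, then $i\ge\max\{\ell(u),\ell(v)\}$.
\item $x(v)\le a_v$ for all $v$, $a_v=1$ whenever $\ell(v)>h$, and $\sum_v(a_v-x(v))\le\epsilon n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We measure time in updates. We keep a log of the updates and a search tree of the current edges. Let $\theta:=\lfloor\epsilon n/(10\cdot2^hL)\rfloor\ge1$. Level $i$ works in epochs of $\tau_i:=2^i\theta$ updates. In each epoch it builds a new \emph{version}, which is never modified afterwards. The \emph{stamp} $s_i$ of the version is the time at which its epoch began. For $i<L$, its \emph{parent} is the latest version of level $i+1$ that was complete at time $s_i$. The initial versions are empty and have stamp $0$. At any time $s$, the latest complete version of level $i$ has stamp at least $s-2\tau_i$.

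\emph{Building a version.} A version has an edge set $E_i$, vertex loads, and a set of \emph{survivors}. For $i=L$, the set $E_L$ is the edge set at time $s_L$, and the loads start at $0$. For $i<L$, the loads start as in the parent, and $E_i$ is obtained by applying the updates in $(s_{i+1},s_i]$ to the survivors of the parent. In doing so we ignore the insertions at any \emph{busy} vertex, meaning one with more than $2^i$ insertions in this interval. The interval has at most $2\tau_{i+1}=4\tau_i$ updates, so at most $8\theta$ vertices are busy. By induction, all edges of $E_i$ are present at time $s_i$.

We then scan $E_i$. If both endpoints of an edge have load at most $1-2^{-i}$, we \emph{select} the edge and add $2^{-i}$ to both loads. A vertex is \emph{saturated at level $i$} if its load exceeds $1-2^{-i}$ after the scan. The survivors are the edges of $E_i$ with no saturated endpoint. Every survivor was selected, so the survivors have maximum degree at most $2^i$. It follows that $E_i$ has maximum degree at most $3\cdot2^i$ on every level.

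Finally, we color $E_i$ greedily with $2^{i+3}$ colors and store the colors in a table. Each vertex counts its used colors in every dyadic range. A color that is unused at both endpoints of an edge is found in $O(\log n)$ time, by repeatedly moving to a half in which their two counts sum to less than its size.

All this takes $\Ot(2^in)$ time and reads only the log and complete versions. (The set $E_L$ is computed from the previous version of level $L$.) We spread the work evenly over the epoch. The worst-case update time is therefore $\poly\log n$.

\emph{The maintained objects.} Take the latest complete version of level $h$ and its ancestors. In this chain, the version of level $i$ is at most $2(\tau_h+\dots+\tau_i)\le4\tau_i$ updates old. Let $\ell(v)$ be the highest level at which $v$ is saturated, or $h$ if there is none. Let $a_v=1$ if $\ell(v)>h$, and otherwise let $a_v$ be the load of $v$ after level $h$. Let $X_i$ consist of the selected edges of $E_i$ that are currently in $G$. Let $G_i$ consist of the edges $uv\in E_i$ that are currently in $G$ and satisfy $i\le\max\{\ell(u),\ell(v)\}$. These conditions are tested when an edge is looked up.

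A vertex saturated above level $i$ has no selected edge on level $i$, which gives (P2).

For (P3), at most $4\tau_i$ selected edges of level $i$ have since been deleted. Over all levels, this removes at most $8\theta L$ from the sum of the loads. A saturated vertex has load above $1-2^{-h}$. So $\sum_v(a_v-x(v))\le8\theta L+2^{-h}n\le\epsilon n$.

For (P1), take a current edge $uv$ that was last inserted by time $s_h$ and has no endpoint that is busy in the chain. It enters some $E_i$. It is then passed down until it reaches a level $j$ at which an endpoint is saturated, or reaches $j=h$. In both cases $uv\in G_j$. So a maximum matching of $G$ has at most $2\tau_h+8\theta L\le\epsilon n$ edges outside $G'$.
\end{proof}

\subsection{Local Access to a Greedy Matching}

We need a version of the local greedy algorithm of \cite{NO08,YYI09,Beh21} in which each step processes a whole random matching, drawn from an arbitrary distribution. Our proof is a potential argument in the spirit of the analyses of greedy independent sets by Dalirrooyfard, Makarychev, and Mitrovi\'c \cite{DMM24,DMM26}.

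Let $Z_1,Z_2,\dots$ be independent, identically distributed random matchings on a set of $n'$ nodes. Step $t$ of the greedy process adds every edge of $Z_t$ whose endpoints are both unmatched. The following procedure decides whether $v$ is matched after step $t$.
\begin{quote}
$\Matched(v,t)$: For $s=1,\dots,t$: if $Z_s$ contains an edge $vw$ and $\Matched(w,s-1)$ is false, return true. If the loop ends, return false.
\end{quote}
Let $\cost_t(v)$ be the number of loop iterations it performs, including those of recursive calls.

\begin{lemma}\label{lem:greedy}
For every $t$, we have $\E\sum_v\cost_t(v)\le2tn'$.
\end{lemma}
\begin{proof}
Let $\lambda_{vw}:=\Pr[vw\in Z_1]$, and let $S_t$ be the set of nodes that are unmatched after step $t$. Define
\[
q_t(v):=\sum_{w\in S_t}\lambda_{vw},\qquad
c_t(w):=\sum_v\lambda_{vw}\cost_t(v),\qquad
\Phi_t:=\sum_v\cost_t(v)\,q_t(v)=\sum_{w\in S_t}c_t(w).
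\]
Condition on the first $t$ steps. A node $w\in S_t$ is matched in the next step with probability $q_t(w)$. Its cost increases by $1$, plus $\cost_t(v)$ if $vw\in Z_{t+1}$, and hence by $1+c_t(w)$ in expectation. The cost of a node outside $S_t$ does not change. Since $q_{t+1}\le q_t$,
\[
\Phi_{t+1}\le\sum_{w\in S_{t+1}}c_t(w)+\sum_{w\in S_t}\big(\cost_{t+1}(w)-\cost_t(w)\big)\,q_t(w).
\]
The conditional expectation of the right side is
\[
\sum_{w\in S_t}\big(1-q_t(w)\big)c_t(w)+\sum_{w\in S_t}\big(1+c_t(w)\big)q_t(w)=\Phi_t+\sum_{w\in S_t}q_t(w).
\]
The last sum is the expected number of nodes matched in step $t+1$. As $\Phi_0=0$, we get $\E[\Phi_t]\le n'$ for all $t$. Each step therefore increases the expected total cost by $\E\sum_{w\in S_t}(1+c_t(w))\le n'+\E[\Phi_t]\le2n'$.
\end{proof}

The next lemma shows that the residual capacity of a vertex costs only about $2^{\ell(v)}$ to compute.

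\begin{lemma}\label{lem:oracle}
Fix a plan for $H=G'$ in which all vertices of $R$ have level $h$. In expected $\Ot(n)$ time, we can draw a random seed that determines a maximal matching $Y$ of $\Gamma$ and numbers $C_i(v)$ with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=3pt]
\item $y(v)$ can be computed in time $C_L(v)$.
\item If $\ell(v)\le i$, then $r_v$ can be computed in time $C_i(v)$.
\item $\E\sum_vC_i(v)=\Ot(2^in)$ for every level $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the vertices. For a level $i$, a color $c$, and $\sigma\in[K]$, the \emph{class} $(i,c,\sigma)$ consists of the edges $(u,k)(v,k')$ of $\Gamma$ such that $u<v$, the edge $uv$ has color $c$ in $G_i$, and $k'-k\equiv\sigma\pmod K$. Each class is a matching, in which the partner of a node can be found in $O(\log n)$ time. There are at most $32nK$ classes, and they cover $\Gamma$.

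Let $n_i:=\lceil2^{i+3}KL\ln(64nK)\rceil$. The seed is a sequence of $n_L=\Ot(n)$ independent classes. Each is drawn by choosing a uniform level and then a uniform class of that level. By a union bound, with probability at least $1/2$, for every $i$ all classes of level $i$ occur among the first $n_i$. We redraw the seed until this holds. This at most doubles the expectations in Lemma~\ref{lem:greedy}.

Let $Y$ be the result of the greedy process on the seed. It is maximal because every class occurs. Let $C_i(v)$ be the time needed to run $\Matched((v,k),n_i)$ for all $k\in[K]$. Then (i) is immediate and (iii) follows from Lemma~\ref{lem:greedy}.

For (ii), note that $r_v=0$ unless $v$ is held. If $v$ is held, its nodes are adjacent in $\Gamma$ only to nodes of free vertices, which have level $h$. By (P2), each such edge lies in a class of level at most $\ell(v)\le i$. So a node of $v$ that is unmatched after step $n_i$ has no unmatched neighbor, and it stays unmatched.
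\end{proof}

\subsection{The Query Algorithm}

The algorithm communicates along the edges of $x$ through the following subroutine. Its input is a vector $q\in[0,1]^V$, whose entries are evaluated only when needed.

\begin{quote}
$\Gather(q)$: Sample each pair $(v,i)$ with $\ell(v)\le i$ independently with probability $2^{h-i}$. For each sampled pair, evaluate $q_v$ and send it to all neighbors of $v$ in $X_i$. Return, for each vertex $u$, the multiset $Q_u$ of values it received.
\end{quote}
We write $Q_u^{(k)}$ for the $k$-th smallest element of $Q_u$, with $Q_u^{(k)}:=1$ if $|Q_u|<k$. The remaining parameters are
\[
\Lambda:=\epsilon^{-2},\qquad k_1:=\epsilon^{-4},\qquad k_2:=\epsilon^{-5},\qquad\eta:=\epsilon^5,\qquad T:=\epsilon^{-6}.
\]

\begin{algorithm}\label{alg:query}
Let $p^1:=0\in[0,1]^V$. For $t=1,\dots,T$, using fresh randomness in every step:
\begin{enumerate}[itemsep=0pt,topsep=3pt]
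\item Let $P^t:=\Gather(p^t)$, and set $z'_u:=1-(P^t_u)^{(k_1)}$ for all $u$.
\item Let $Q:=\Gather(z')$, and set $z''_u:=1-Q_u^{(k_2)}$ for all $u$. Let $z^t:=(z'+z'')/2$.
\item Put each vertex $v$ in $A$ independently with probability $a_v$. Apply the rule to $H=G'$, $A$ and $z^t$, and draw a seed for the resulting plan by Lemma~\ref{lem:oracle}. This determines $y^t$, $r^t$ and $\val^t$, which we do not compute.
\item Define, without computing them,
\[
\widehat\nabla^t_v:=r^t_v-\Lambda2^{-h}\,\big|\{s\in P^t_v:s<1-p^t_v\}\big|,\qquad
p^{t+1}_v:=\min\big\{1,(p^t_v-\eta\widehat\nabla^t_v)^+\big\}.
\]
\end{enumerate}
Finally, choose $t\in[T]$ and $v\in V$ uniformly, and return $\widetilde\mu':=n\big(y^t(v)/2+z^t_vr^t_v\big)$.
\end{algorithm}

Step 3 is legitimate. By (P3), all vertices of $R$ have level $h$. By (P2), $G'[R]\subseteq G_h$, so this graph has $O(n)$ edges and can be listed in $\Ot(n)$ time. Since $y^t(v)+r^t_v\le1$, we have
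\begin{equation}\label{eq:unbiased}
\widetilde\mu'\in[0,n]\qquad\text{and}\qquad\E[\widetilde\mu']=\frac1T\sum_t\E[\val^t].
\end{equation}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:query} can be implemented in expected $\Ot(n)$ time.
\end{lemma}
\begin{proof}
We store the prices, plans, seeds and multisets of all rounds. A sampled pair $(v,i)$ sends its messages in $\Ot(2^i)$ time, so a call to $\Gather$ spends expected $\Ot(n)$ time on messages. In particular, the multisets have expected total size $\Ot(n)$.

To evaluate $p^t_v$ for a sampled pair $(v,i)$, we replay step 4 at the vertex $v$ for the rounds $t'<t$. This needs only the multisets $P^{t'}_v$ and the numbers $r^{t'}_v$, and no entry of $p$ at another vertex. As $\ell(v)\le i$, the number $r^{t'}_v$ takes time $C^{t'}_i(v)$, the quantity of Lemma~\ref{lem:oracle} for round $t'$. The sampling is independent of the earlier rounds. So the expected time for all evaluations in round $t$ is
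\[
\sum_{t'<t}\ \sum_i2^{h-i}\cdot\E\sum_v\Ot\big(C^{t'}_i(v)+|P^{t'}_v|+1\big)=\sum_{t'<t}\ \sum_i2^{h-i}\cdot\Ot(2^in)=\Ot(n).
\]
The output concerns one uniform vertex, and so takes expected time $\Ot(2^L)=\Ot(n)$. All other work takes expected $\Ot(n)$ time per round, and $T$ is a constant.
\end{proof}

\subsection{The Prices}

We show that $z^t$ nearly covers the edges of $x$, and that it exceeds $p^t$ only to the extent that $p^t$ fails to cover them. We measure this failure by
\[
\Pi(p):=\sum_{uv}x_{uv}(1-p_u-p_v)^+,
\]
where the sum is over unordered pairs.

\begin{claim}\label{cl:gather}
Fix $q\in[0,1]^V$, a vertex $u$, and an integer $k\ge1$, and let $Q=\Gather(q)$.
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=3pt]
\item For any $f:[0,1]\to[0,1]$, the variable $2^{-h}\sum_{s\in Q_u}f(s)$ has mean $\sum_vx_{uv}f(q_v)$ and variance at most $2^{-h}$.
\item $\E\sum_{v:\,q_v<Q_u^{(k)}}x_{uv}\le k2^{-h}$.
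\item For any $\xi\in[0,1]$, we have $\E\big(1-Q_u^{(k)}-\xi\big)^+\le\frac{2^h}k\sum_vx_{uv}(1-q_v-\xi)^+$.
\end{enumerate}
\end{claim}
\begin{proof}
By (P2), each pair $(v,i)$ with $uv\in X_i$ is sampled independently with probability $2^{h-i}$. Together with $x(u)\le1$, this gives (i).

For (ii), order these pairs by $q_v$. Let $\mathcal E_{v,i}$ be the event that fewer than $k$ pairs before $(v,i)$ are sampled. This event holds whenever $q_v<Q_u^{(k)}$, and it is independent of whether $(v,i)$ is sampled. So the expectation is at most
\[
\sum_{(v,i)}2^{-i}\Pr[\mathcal E_{v,i}]=2^{-h}\sum_{(v,i)}\Pr[\mathcal E_{v,i}\text{ holds and }(v,i)\text{ is sampled}]\le k2^{-h}.
\]

For (iii), note that $\big(1-Q_u^{(k)}-\xi\big)^+\le\frac1k\sum_{s\in Q_u}(1-s-\xi)^+$, and apply (i).
\end{proof}

\begin{claim}\label{cl:prices}
Condition on the rounds before round $t$, and write $p=p^t$ and $z=z^t$. Then
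\[
\text{(a)}\quad\E\sum_{uv:\,z_u+z_v<1}x_{uv}\le\epsilon n,
\qquad\qquad
\text{(b)}\quad\E\sum_u(z_u-p_u)^+\le\Lambda\,\Pi(p)+\epsilon n .
\]
\end{claim}
\begin{proof}
(a) If $z_u+z_v<1$, then $z''_u+z'_v<1$ or $z''_v+z'_u<1$. The inequality $z''_u+z'_v<1$ says that $z'_v<Q_u^{(k_2)}$. By Claim~\ref{cl:gather}(ii), for each $u$ the expected weight of such edges $uv$ is at most $k_22^{-h}=\epsilon$.

(b) Claim~\ref{cl:gather}(iii) with $\xi=p_u$ gives
\[
\E\sum_u(z'_u-p_u)^+\le\frac{2^h}{k_1}\cdot2\,\Pi(p)=2\Lambda\,\Pi(p).
\]
Next condition on $z'$, and apply Claim~\ref{cl:gather}(iii) to the second call. This gives
\[
\E\Big[\sum_u(z''_u-p_u)^+\,\Big|\,z'\Big]\le\frac1\epsilon\sum_u\sum_vx_{uv}(1-z'_v-p_u)^+\le\frac1\epsilon\sum_v\ \sum_{u:\,p_u<(P^t_v)^{(k_1)}}x_{uv}.
\]
By Claim~\ref{cl:gather}(ii) for the first call, the right side has expectation at most $\epsilon^{-1}nk_12^{-h}=\epsilon n$. Averaging the bounds for $z'$ and $z''$ proves (b).
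\end{proof}

\subsection{The Approximation Guarantee}

\begin{lemma}\label{lem:lb}
$\E[\widetilde\mu']\ge\alpha\mu(G)-O(\epsilon n)$.
\end{lemma}
\begin{proof}
Fix a round $t$ and put $w_v:=z^t_v-B(z^t_v)\in[-1,1]$. The set $A$ is drawn independently of $z^t$. So Definition~\ref{def:rule} and (P1) give
\[
\E[\val^t]\ge\alpha\mu(G)+\E\sum_va_vw_v-O(\epsilon n).
\]
By (P3), $\sum_va_vw_v\ge\sum_{uv}x_{uv}(w_u+w_v)-\epsilon n$. By \eqref{eq:balanced}, the term $w_u+w_v$ is nonnegative unless $z^t_u+z^t_v<1$, and it is always at least $-2$. Claim~\ref{cl:prices}(a) now gives $\E\sum_va_vw_v\ge-3\epsilon n$. The lemma follows from \eqref{eq:unbiased}.
\end{proof}

For the upper bound, we show that the value assigned to the residual capacities can be realized, on average over the rounds, on the edges of $x$.

\begin{lemma}\label{lem:ub}
$\E[\widetilde\mu']\le\mu(G)+6\epsilon n$.
\end{lemma}
\begin{proof}
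Let $\Psi(p,r):=\langle r,p\rangle+\Lambda\Pi(p)$, which is convex in $p$ and affine in $r$. Let $\bar y$ and $\bar r$ be the averages of $y^t$ and $r^t$ over the rounds. Since $r^t\in[0,1]^V$, we have $\langle r^t,z^t\rangle\le\langle r^t,p^t\rangle+\sum_u(z^t_u-p^t_u)^+$. By Claim~\ref{cl:prices}(b),
\begin{equation}\label{eq:one}
\E[\val^t]\le\E\big[|y^t|+\Psi(p^t,r^t)\big]+\epsilon n .
\end{equation}

A subgradient of $\Psi(\cdot,r^t)$ at $p^t$ is given by
\[
\nabla^t_v:=r^t_v-\Lambda\sum_ux_{uv}\one[p^t_u+p^t_v<1],
\]
and $|\nabla^t_v|\le\Lambda$. The error $e^t:=\widehat\nabla^t-\nabla^t$ does not involve $r^t$. By Claim~\ref{cl:gather}(i), $\E[(e^t_v)^2]\le\Lambda^22^{-h}=\epsilon^2$. Hence $\E\|e^t\|_1\le\epsilon n$ and $\E\|\widehat\nabla^t\|_2^2\le4\Lambda^2n$.

Projection onto $[0,1]^V$ does not increase distances. So for every outcome and every $p\in[0,1]^V$,
\[
\|p^{t+1}-p\|_2^2\le\|p^t-p\|_2^2-2\eta\langle\widehat\nabla^t,p^t-p\rangle+\eta^2\|\widehat\nabla^t\|_2^2 .
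\]
By convexity, $\Psi(p^t,r^t)-\Psi(p,r^t)\le\langle\widehat\nabla^t,p^t-p\rangle+\|e^t\|_1$. Summing over $t$ and choosing the best $p$ for the given outcome, we obtain
\[
\frac1T\sum_t\Psi(p^t,r^t)\le\min_{p\in[0,1]^V}\Psi(p,\bar r)+\frac n{2\eta T}+\frac1T\sum_t\Big(\frac\eta2\|\widehat\nabla^t\|_2^2+\|e^t\|_1\Big).
\]
As $1/(\eta T)=\eta\Lambda^2=\epsilon$, the terms after the minimum have expectation at most $4\epsilon n$. With \eqref{eq:unbiased} and \eqref{eq:one}, this gives
\begin{equation}\label{eq:two}
\E[\widetilde\mu']\le\E\Big[|\bar y|+\min_{p\in[0,1]^V}\Psi(p,\bar r)\Big]+5\epsilon n .
\end{equation}

By LP duality,
\[
\min_{p\in[0,1]^V}\Psi(p,\bar r)=\max\big\{|x'|:\ 0\le x'\le\Lambda x,\ \ x'(v)\le\bar r_v\text{ for all }v\big\}.
\]
(Dual values above $1$ never help.) Let $x'$ attain the maximum. It is supported on edges of $G$, and its weights are at most $\Lambda2^{1-h}\le2\epsilon^2$. Moreover, $\bar y\in\mathcal P(G)$ and $\bar y(v)+x'(v)\le\bar y(v)+\bar r_v\le1$. By Fact~\ref{fact:blossom}, $|\bar y|+|x'|\le(1+2\epsilon)\mu(G)\le\mu(G)+\epsilon n$ for every outcome. Substituting in \eqref{eq:two} completes the proof.
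\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:framework}]
We maintain the data structure of Lemma~\ref{lem:ds}. On a query we run Algorithm~\ref{alg:query}. If it exceeds $1/\epsilon$ times the bound of Lemma~\ref{lem:time}, we stop it and set $\widetilde\mu':=0$. By Markov's inequality and \eqref{eq:unbiased}, this lowers $\E[\widetilde\mu']$ by at most $\epsilon n$, and it cannot raise it. We return $\widetilde\mu:=\widetilde\mu'-6\epsilon n\in[-n,n]$. A query then takes $\Ot(n)$ time in the worst case, and Lemmas~\ref{lem:lb} and~\ref{lem:ub} give
\[
\alpha\mu(G)-O(\epsilon n)\le\E[\widetilde\mu]\le\mu(G).
\]
The data structure is deterministic and each query uses fresh randomness, so these bounds hold against adaptive adversaries. After rescaling $\epsilon$, Proposition~\ref{prop:reduction} proves the lemma. Together with Lemma~\ref{lem:rule}, this proves Theorem~\ref{thm:main}.
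\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AG13} K.~J. Ahn and S.~Guha. Linear programming in the semi-streaming model with application to the maximum matching problem. \emph{Inf. Comput.}, 2013.
\bibitem{AKK25} S.~Assadi, S.~Khanna, and P.~Kiss. Improved bounds for fully dynamic matching via ordered Ruzsa--Szemer\'edi graphs. In \emph{SODA}, 2025.
\bibitem{ABR24} A.~Azarmehr, S.~Behnezhad, and M.~Roghani. Fully dynamic matching: $(2-\sqrt2)$-approximation in polylog update time. In \emph{SODA}, 2024.
\bibitem{BGS11} S.~Baswana, M.~Gupta, and S.~Sen. Fully dynamic maximal matching in $O(\log n)$ update time. In \emph{FOCS}, 2011.
\bibitem{Beh21} S.~Behnezhad. Time-optimal sublinear algorithms for matching and vertex cover. In \emph{FOCS}, 2021.
\bibitem{Beh23} S.~Behnezhad. Dynamic algorithms for maximum matching size. In \emph{SODA}, 2023. arXiv:2207.07607.
\bibitem{BG24} S.~Behnezhad and A.~Ghafari. Fully dynamic matching and ordered Ruzsa--Szemer\'edi graphs. In \emph{FOCS}, 2024.
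\bibitem{BK22} S.~Behnezhad and S.~Khanna. New trade-offs for fully dynamic matching via hierarchical EDCS. In \emph{SODA}, 2022.
\bibitem{BRR23} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Sublinear time algorithms and complexity of approximate maximum matching. In \emph{STOC}, 2023.
\bibitem{BS15} A.~Bernstein and C.~Stein. Fully dynamic matching in bipartite graphs. In \emph{ICALP}, 2015.
\bibitem{BS16} A.~Bernstein and C.~Stein. Faster fully dynamic matchings with small approximation ratios. In \emph{SODA}, 2016.
\bibitem{BHI18} S.~Bhattacharya, M.~Henzinger, and G.~F. Italiano. Deterministic fully dynamic data structures for vertex cover and matching. \emph{SIAM J. Comput.}, 2018.
\bibitem{BHN17} S.~Bhattacharya, M.~Henzinger, and D.~Nanongkai. Fully dynamic approximate maximum matching and minimum vertex cover in $O(\log^3n)$ worst case update time. In \emph{SODA}, 2017.
\bibitem{BKS23} S.~Bhattacharya, P.~Kiss, and T.~Saranurak. Dynamic $(1+\epsilon)$-approximate matching size in truly sublinear update time. In \emph{FOCS}, 2023.
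\bibitem{BKSW23} S.~Bhattacharya, P.~Kiss, T.~Saranurak, and D.~Wajc. Dynamic matching with better-than-2 approximation in polylogarithmic update time. In \emph{SODA}, 2023.
\bibitem{DMM24} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. Pruned Pivot: Correlation clustering algorithm for dynamic, parallel, and local computation models. In \emph{ICML}, 2024.
\bibitem{DMM26} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. A simple average-case analysis of recursive randomized greedy MIS. arXiv:2604.01462, 2026.
\bibitem{DP14} R.~Duan and S.~Pettie. Linear-time approximation for maximum weight matching. \emph{J. ACM}, 2014.
\bibitem{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards B}, 1965.
\bibitem{FW56} M.~Frank and P.~Wolfe. An algorithm for quadratic programming. \emph{Naval Res. Logist. Quart.}, 1956.
\bibitem{KP00} B.~Kalyanasundaram and K.~Pruhs. An optimal deterministic algorithm for online $b$-matching. \emph{Theor. Comput. Sci.}, 2000.
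\bibitem{Kis22} P.~Kiss. Deterministic dynamic matching in worst-case update time. In \emph{ITCS}, 2022.
\bibitem{Kon18} C.~Konrad. A simple augmentation method for matchings with applications to streaming algorithms. In \emph{MFCS}, 2018.
\bibitem{KN21} C.~Konrad and K.~K. Naidu. On two-pass streaming algorithms for maximum bipartite matching. In \emph{APPROX}, 2021.
\bibitem{NO08} H.~N. Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. In \emph{FOCS}, 2008.
\bibitem{YYI09} Y.~Yoshida, M.~Yamamoto, and H.~Ito. An improved constant-time approximation algorithm for maximum matchings. In \emph{STOC}, 2009.
\bibitem{Zin03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.
\end{thebibliography}

\end{document}
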